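# Structure theory for tamed spaces up to the sharp Kato constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study metric measure spaces that satisfy the Bochner inequality with dimension $n$ and a measure $-\kappa$ as lower Ricci bound. If the Kato constant of $\kappa$ is less than $\frac{n-1}{n-2}$, we prove that the space is rectifiable, has constant dimension, and has Euclidean tangents almost everywhere. In the same range we prove uniform doubling and Poincaré inequalities, and we show that Gromov–Hausdorff limits are rectifiable of constant dimension. The range contains the whole extended Kato class. It is optimal for doubling and precompactness, and it enlarges the known range even for smooth manifolds.

## 1. Introduction

### Setting

Let $(X,d,m)$ be a proper geodesic space with more than one point and with a Radon measure of full support. We make the two first-order assumptions of RCD theory.

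- $X$ is *infinitesimally Hilbertian*. Thus the Cheeger energy $\mathcal E(f,g)=\int\Gamma(f,g)\,dm$ is a strongly local regular Dirichlet form, with domain $\mathcal F$, generator $\Delta$ and semigroup $P_t=e^{t\Delta}$.
- $X$ has the *Sobolev-to-Lipschitz property*: every $f\in\mathcal F$ with $|\nabla f|^2:=\Gamma(f)\le1$ has a $1$-Lipschitz version.

Write $V(x,r)=m(B(x,r))$. Let $\kappa\ge0$ be a smooth measure in the sense of [FOT], with additive functional $A_t$. Its Kato constant is
$$\mathsf k_T(\kappa)=\text{q-}\sup_x\mathbb E_x[A_T]=\Big\|\int_0^TP_t\kappa\,dt\Big\|_\infty .$$
The extended Kato class is defined by $\mathsf k_T(\kappa)<1$ for some $T$.

Put $\mathcal B=\mathcal F_{loc}\cap L^\infty_{loc}$, and let $\mathcal B_c$ consist of its compactly supported elements. We always use quasi-continuous versions. Let
$$\mathcal T=\{f\in D(\Delta): f,\Delta f\in\mathcal F\cap L^\infty\},$$
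which is dense in $\mathcal F$, and let $\mathcal A$ be the unital algebra it generates.

**Definition.** $X$ satisfies $\mathrm{BE}(-\kappa,n)$ if $\Gamma(f)\in\mathcal B$ for all $f\in\mathcal T$, and if for all $f\in\mathcal A$ and $0\le\phi\in\mathcal B_c$,
$$\Lambda_f(\phi):=-\tfrac12\mathcal E(\Gamma(f),\phi)-\int\phi\,\Gamma(f,\Delta f)\,dm+\int\phi\,\Gamma(f)\,d\kappa\ \ge\ \frac1n\int\phi\,(\Delta f)^2dm .$$
Let $\mathcal M(n,\delta,T)$ be the class of spaces satisfying this for some $\kappa$ with $\mathsf k_T(\kappa)\le\delta$.

A complete $n$-manifold satisfies the definition with $\kappa=\mathrm{Ric}_-\,\mathrm{vol}$.

So does every space satisfying the taming condition $\mathrm{BE}_2(-\kappa,n)$ of Erbar–Rigoni–Sturm–Tamanini with $\mathsf k_T(\kappa)<\frac12$, the range in which their second-order calculus is developed. Indeed, by [ERST, §6] (see also [Br]), their test functions form an algebra on which $\Gamma(f)\in\mathcal F\cap L^\infty$ and the inequality above holds. Their bound $\|\nabla P_tg\|_\infty\le Ct^{-1/2}\|g\|_\infty$, applied to $f=P_1f-\int_0^1P_t\Delta f\,dt$, shows that this algebra contains $\mathcal T$. For larger $\kappa$, the operator $\Delta+2\kappa$ in their formulation need not be semibounded, which is why we use the local formulation.

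### Previous results

For $\mathrm{RCD}(K,n)$ spaces, rectifiability is due to Mondino–Naber [MN] and constancy of dimension to Brué–Semola [BS]. These results extend work of Cheeger–Colding and Colding–Naber.

For smooth manifolds, after work of Rose [R] and Carron [C], the best known result is that of Carron–Mondello–Tewodrose [CMT2]. If $\mathsf k_T<\frac1{n-2}$, the manifold is uniformly bi-Lipschitz to an RCD space. This gives doubling, the Poincaré inequality, and rectifiable limits of constant dimension.

A structure theory for tamed spaces was proposed in [Br] and by Braun–Rigoni–Rose–Tewodrose [BRRT]. The latter prove doubling, the Poincaré inequality and precompactness when $\mathsf k_T<\min\{1,\frac1{2|n-2|}\}$. They also assume finite mass, a heat kernel, and the bounded interpolation property, which implies the Sobolev-to-Lipschitz property.

### New results

Set $\delta_n=\frac{n-1}{n-2}$ for $n>2$, and $\delta_n=\infty$ for $1\le n\le2$. Note that $\delta_n>1$.

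**Theorem A (structure).** Let $X\in\mathcal M(n,\delta,T)$ with $\delta<\delta_n$. There is an integer $1\le\ell\le n$ with the following properties.

1. For every $\varepsilon>0$, $m$-almost all of $X$ is covered by countably many compact sets, each $(1+\varepsilon)$-bi-Lipschitz to a subset of $\mathbb R^\ell$.
2. $m\ll\mathcal H^\ell$.
3. At $m$-almost every point, the only measured tangent cone is Euclidean $\mathbb R^\ell$.

**Theorem B (uniform estimates).** If $\delta<\delta_n$, there is $C=C(n,\delta)$ such that on every $X\in\mathcal M(n,\delta,T)$, for $r\le\sqrt T$, $B=B(x,r)$ and $t\le T$,
$$V(x,2r)\le CV(x,r),\qquad \int_B|f-f_B|^2dm\le Cr^2\int_B|\nabla f|^2dm,\qquad \mathrm{Lip}(P_tg)\le \frac{C}{\sqrt t}\|g\|_\infty .$$

**Theorem C (limits).** Let $\delta<\delta_n$. Pointed spaces in $\mathcal M(n,\delta,T)$, normalized by $V(o,\sqrt T)=1$, form a precompact class in the pointed measured Gromov–Hausdorff topology. For every limit other than a point there is an integer $1\le\ell\le n$ such that $m\ll\mathcal H^\ell$ and almost all of the limit is covered by countably many bi-Lipschitz images of subsets of $\mathbb R^\ell$.

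**Theorem D (sharpness).** Let $n\ge3$ be an integer. The smooth $n$-manifolds in $\mathcal M(n,\delta_n,1)$ are not uniformly doubling on radii $r\le1$. For $\delta>\delta_n$, those in $\mathcal M(n,\delta,1)$ are not precompact in the pointed Gromov–Hausdorff topology.

We do not address whether the class is closed under limits, nor the stratification of the singular set.

### Method

The time change used in [CMT2, BRRT] gives a finite-dimensional RCD space only below $\frac1{n-2}$, and we do not reduce to RCD theory. Instead we prove a Bochner inequality that intertwines two different diffusions (§3), and deduce a Laplacian comparison from it (§4). Rectifiability and constancy of dimension then follow from a commutator estimate for the heat kernel (§5), with no splitting theorem and no Lagrangian flows.

By scaling we take $T=1$ until §7. In §§2–4, the constants $c,C>0$ depend only on $n$ and $\delta$.

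## 2. Self-improvement

Let $R_\theta\kappa(x)=\mathbb E_x\int_0^\infty e^{-\theta t}dA_t$. The Markov property gives $\|R_\theta\kappa\|_\infty\le\delta/(1-e^{-\theta})$. By [SV],
$$\int\phi^2d\kappa\le\|R_\theta\kappa\|_\infty\big(\mathcal E(\phi)+\theta\|\phi\|_2^2\big),\qquad\phi\in\mathcal F.\tag{1}$$
Thus $\kappa$ is Radon, and $\Lambda_f$ is a positive functional that is locally continuous for the norm of $\mathcal F$. By [FOT, §2.2], it is integration against a Radon measure $\mu_f$ that charges no polar set.

Let $\gamma(f)\ge(\Delta f)^2/n$ be the density of the absolutely continuous part of $\mu_f$. Define
$$2\,\mathrm{Hess}f(u,v)=\Gamma(u,\Gamma(f,v))+\Gamma(v,\Gamma(f,u))-\Gamma(f,\Gamma(u,v)).$$
We regard finitely many gradients, at almost every point, as Euclidean vectors whose inner products are given by $\Gamma$. The next lemma is Bakry's self-improvement argument; compare [Sa, ERST, Br].

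**Lemma 1.** For $f,u,v\in\mathcal A$, the following hold almost everywhere.

(i) $|\mathrm{Hess}f(u,v)|\le\gamma(f)^{1/2}|\nabla u||\nabla v|$.

(ii) Every Gram matrix $(\Gamma(f_i,f_j))$ with $f_i\in\mathcal A$ has rank at most $n$.

(iii) Let $n\ge2$ and $\beta=\frac1{n-1}$. On $\{\Gamma(f)>0\}$, put $\nu=\nabla f/|\nabla f|$ and $\xi=\nabla\Gamma(f)/(2|\nabla f|)$. Then
$$\gamma(f)\ge(1+\beta)|\xi|^2-2\beta\,\Delta f\,\langle\xi,\nu\rangle+\beta(\Delta f)^2\ \ge\ |\xi|^2 .$$

*Proof.* For a polynomial $\Phi$, the Leibniz rule expresses $\mu_{\Phi(f_0,f_1,\dots)}$ through the polarized measures $\mu_{f_i,f_j}$. On absolutely continuous parts it reads
$$\gamma(\Phi)=\sum\Phi_i\Phi_j\gamma(f_i,f_j)+2\sum\Phi_i\Phi_{jk}\mathrm{Hess}f_i(f_j,f_k)+\sum\Phi_{ij}\Phi_{kl}\Gamma(f_i,f_k)\Gamma(f_j,f_l).$$
Apply this to $f+\frac12\sum S_{ij}(f_i-c_i)(f_j-c_j)$, with $c_i$ rational and $S$ rational symmetric. Outside one null set we may let $c_i\to f_i(x)$. With $G=(\Gamma(f_i,f_j))$, we obtain, for all symmetric $S$,
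$$\gamma(f)+2\sum S_{ij}\mathrm{Hess}f(f_i,f_j)+\mathrm{tr}(SGSG)\ge\tfrac1n\big(\Delta f+\mathrm{tr}(SG)\big)^2.\tag{2}$$

For (i), take $(f_1,f_2)=(u,v)$ and $S$ off-diagonal. This gives $\gamma(f)+2s\,\mathrm{Hess}f(u,v)+s^2\Gamma(u)\Gamma(v)\ge0$ for all $s$.

For (ii), take $f=0$ and let $S$ be the pseudoinverse of $G$.

For (iii), take $(f_1,f_2)=(f,g)$ and $S_{22}=0$. Since $2\,\mathrm{Hess}f(f,g)=\Gamma(\Gamma(f),g)$, inequality (2) becomes
$$\gamma(f)+4\langle\xi,Y\rangle+2|Y|^2+2\langle Y,\nu\rangle^2\ge\tfrac1n(\Delta f+2\langle Y,\nu\rangle)^2$$
for all $Y$ in the span of $\nabla f$ and $\nabla g$. By density this holds for $g\in\mathcal F_{loc}$, in particular for $g=\Gamma(f)$. Write $\xi=a\nu+\xi^\perp$ and choose $Y=-\xi^\perp+\frac12(\beta(\Delta f-a)-a)\nu$. The result is
$$\gamma(f)\ge2|\xi^\perp|^2+a^2+\beta(\Delta f-a)^2,$$
which implies (iii) because $\beta\le1$. ∎

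## 3. An intertwined Bochner inequality

In §§3–4 we may assume $n>2$, after increasing $n$ while keeping $\delta<\delta_n$. Put
$$\beta=\frac1{n-1},\qquad \alpha=1-\beta=\frac1{\delta_n}.$$

### The gauge

Since $\alpha\delta<1$, we can fix $\theta=\theta(n,\delta)$ with $\alpha\delta/(1-e^{-\theta})<1$. This is the only place where the size of $\delta$ is used.

Let $\kappa_j=1_{B(o,j)}\kappa$. The Neumann series solves $U_j=1+\alpha R_\theta(U_j\kappa_j)$, with $1\le U_j\le U_{j+1}\le C$. Moreover $U_j-1\in\mathcal F$ and
$$\mathcal E(U_j,\phi)+\theta\int(U_j-1)\phi\,dm=\alpha\int U_j\phi\,d\kappa_j .$$
Testing with $\eta^2U_j$, for a Lipschitz cutoff $\eta$, bounds $U_j$ locally in $\mathcal F$. Hence $U=\lim U_j$ lies in $\mathcal B$, and it is quasi-continuous by the Banach–Saks theorem. It satisfies $1\le U\le C$ and
$$\mathcal E(U,\phi)\ge\alpha\int U\phi\,d\kappa-\theta\int U\phi\,dm\qquad(0\le\phi\in\mathcal B_c).\tag{3}$$
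Set $w=\alpha^{-1}\log U\in[0,C]$ and $K=\theta/\alpha$. Testing (3) with $\phi/U$ gives
$$\mathcal E(w,\phi)\ge\int\phi\,d\kappa+\int\phi\,(\alpha|\nabla w|^2-K)\,dm.\tag{4}$$
Testing (4) with $\phi^2$ gives $\int\phi^2|\nabla w|^2dm\le C\|\phi\|_{\mathcal F}^2$. Therefore multiplication by any power of $e^w$ preserves $\mathcal F$.

We use two Dirichlet forms with domain $\mathcal F$:

- $\mathcal E$ on $L^2(m_1)$, where $m_1=e^{2\beta w}m$. Its generator is $L=e^{-2\beta w}\Delta$, and its semigroup is $H_t$.
- $\hat{\mathcal E}(f)=\int U^2\Gamma(f)\,dm$ on $L^2(\hat m)$, where $\hat m=e^{2w}m=U^2m_1$. Its generator is $\hat L$, and its semigroup is $\hat H_t$.

The class $\mathcal T$ is unchanged if $\Delta$ is replaced by $L$, so $H_t$ preserves it. Finally, put $Q(f,g)=e^{-2w}\Gamma(f,g)$.

**Proposition 2.** Let $f\in\mathcal T$, and let $0\le\phi\in D(\hat L)$ with $\phi,\hat L\phi\in L^\infty$. Then
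$$\frac12\int Q(f)\,\hat L\phi\,d\hat m\ge\int\phi\,\big[Q(f,Lf)-KQ(f)+c(Lf)^2\big]d\hat m .$$

*Proof.* Write $G=\Gamma(f)$, $Q=Q(f)$ and $D=\Delta f$. First let $0\le\phi\in\mathcal B_c$, and put $\psi=e^{-2\beta w}\phi$. Then
$$\begin{aligned}-\tfrac12\hat{\mathcal E}(Q,\phi)&=-\tfrac12\int\langle\nabla G-2G\nabla w,\nabla\psi+2\beta\psi\nabla w\rangle\,dm\\&=-\tfrac12\mathcal E(G,\psi)+\mathcal E(w,G\psi)+\int\psi\big[2\beta G|\nabla w|^2-(1+\beta)\Gamma(G,w)\big]dm .\end{aligned}$$
Apply $\Lambda_f(\psi)\ge\int\psi\gamma(f)\,dm$ to the first term and (4) to the second. The integrals against $\kappa$ cancel. Since $\Gamma(f,D)=e^{2\beta w}\Gamma(f,Lf)+2\beta D\,\Gamma(f,w)$ and $\alpha+2\beta=1+\beta$, we get
$$-\tfrac12\hat{\mathcal E}(Q,\phi)\ge\int\phi\,[Q(f,Lf)-KQ]\,d\hat m+\int\psi\,\Theta\,dm,$$
where
$$\Theta=\gamma(f)+2\beta D\,\Gamma(f,w)+(1+\beta)\big(G|\nabla w|^2-\Gamma(G,w)\big).$$
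On $\{G>0\}$ put $z=\xi-|\nabla f|\nabla w$. Lemma 1(iii) gives
$$\Theta\ge(1+\beta)|z|^2-2\beta D\langle z,\nu\rangle+\beta D^2\ge|z|^2+\beta(|z|-|D|)^2\ge\max\{|z|^2,D^2/n\}.$$
Also $|\nabla Q|^2/Q=4e^{-2w}|z|^2$. On $\{G=0\}$ we have $\nabla G=0$ and $\Theta\ge D^2/n$. With the convention $0/0=0$, it follows that
$$-\tfrac12\hat{\mathcal E}(Q,\phi)\ge\int\phi\Big[Q(f,Lf)-KQ+c(Lf)^2+c\frac{|\nabla Q|^2}Q\Big]d\hat m.\tag{5}$$

It remains to remove the compact support. Take cutoffs $\eta=\eta_R\uparrow1$ with $|\nabla\eta|\le1/R$. Both $Q$ and $Q(f,Lf)$ are integrable. So (5) with $\phi=\eta^2$ and Young's inequality give $|\nabla Q|^2/Q\in L^1$, hence $|\nabla Q|\in L^1$.

For $\phi$ as in the statement, the identity $\hat{\mathcal E}(\phi,\eta^2Q\phi)=-\int\eta^2Q\phi\hat L\phi\,d\hat m$ similarly gives $Q|\nabla\phi|^2\in L^1$, hence $Q|\nabla\phi|\in L^1$. Therefore
$$\hat{\mathcal E}(Q,\eta\phi)-\hat{\mathcal E}(\eta Q,\phi)=\int U^2\langle\nabla\eta,\phi\nabla Q-Q\nabla\phi\rangle\,dm\longrightarrow0 .$$
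Apply (5) to $\eta\phi$ and let $R\to\infty$. ∎

**Proposition 3.** For $0<t\le1$, $f\in\mathcal F$ and $g\in L^2\cap L^\infty$,
$$(H_tg)^2+\int_0^t\hat H_{t-s}\Gamma(H_sg)\,ds\le C\hat H_t(g^2),\tag{6}$$
$$Q(H_tf)+ct\,(LH_tf)^2\le e^{2Kt}\hat H_tQ(f),\tag{7}$$
$$\mathrm{Lip}(H_tg)\le Ct^{-1/2}\|g\|_\infty,\qquad\|H_tf-f\|_\infty\le C\sqrt t\,\|\nabla f\|_\infty.\tag{8}$$

*Proof.* Let $\phi$ be as in Proposition 2 and put $\phi_s=\hat H_{t-s}\phi$. By resolvent approximation, such $\phi$ suffice to test almost-everywhere inequalities between $L^1$ functions.

For $v=H_sg$,
$$\begin{aligned}\frac d{ds}\int\frac{v^2}U\phi_s\,d\hat m&=-\mathcal E(v,2vU\phi_s)+\hat{\mathcal E}(v^2/U,\phi_s)\\&=-2\int U\phi_s\Gamma(v)\,dm-\mathcal E(U,v^2\phi_s).\end{aligned}$$
By (3), the last term is at most $\theta\int v^2U^{-1}\phi_s\,d\hat m$. Here (3) extends to $v^2\phi_s$ by cutoff, because $v|\nabla U|\in L^2$. Integration proves (6).

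For $f\in\mathcal T$, the curve $u_s=H_sf$ is $C^1$ in $\mathcal F$. Proposition 2 gives
$$\frac d{ds}\Big(e^{-2Ks}\int Q(u_s)\phi_s\,d\hat m\Big)\le-c\int(Lu_s)^2\phi_s\,d\hat m .$$
By (6), $\hat H_{t-s}[(Lu_s)^2]\ge c(H_{t-s}Lu_s)^2=c(Lu_t)^2$. This proves (7) on $\mathcal T$, and on $\mathcal F$ by density.

By (7), $Q(H_tg)\le C\hat H_{t-s}\Gamma(H_sg)$. Integrating in $s$ and using (6) gives the first bound in (8). Also by (7), $\|LH_tf\|_\infty\le Ct^{-1/2}\|\nabla f\|_\infty$, which gives the second. ∎

Together these bounds give $\|LH_tg\|_\infty\le Ct^{-1}\|g\|_\infty$. Hence $t\mapsto H_tg$ is a smooth curve of bounded Lipschitz functions for $t>0$.

## 4. Proof of Theorem B

### Laplacian comparison and doubling

Let
$$d_w(x,y)=\sup\{u(x)-u(y):u\in\mathcal F_{loc}\cap C(X),\ Q(u)\le1\}.$$
This is the intrinsic distance of $\mathcal E$ on $L^2(\hat m)$, and $d\le d_w\le Cd$. By [St1], it is geodesic and $Q(d_w(x,\cdot))\le1$.

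If $u$ is Lipschitz and $Q(u)\le\lambda^2$ on $B_w(x,r)$, then the $d_w$-slope of $u$ at $x$ is at most $\lambda$. To see this, apply the definition of $d_w$ to
$$\max\{\min(|u-u(x)|/\lambda,r),\ \min(d_w(x,\cdot),r)\}.$$

**Proposition 4.** Let $\rho=d_w(o,\cdot)$ and $O=\{0<\rho<1\}$. Then $Q(\rho)=1$ almost everywhere on $O$. There is $N=N(n,\delta)$ such that
$$-\mathcal E(\rho,\phi)\le(N-1)\int\frac\phi\rho\,d\hat m\qquad(0\le\phi\in\mathrm{Lip}_c(O)).$$

*Proof.* We integrate (7) along a space-time curve, in the spirit of [Ku]. Put
$$f=\min(\rho,1)-1,\qquad \zeta=1_{\{\rho<1\}}\sqrt{1-Q(f)},\qquad F_t=H_tf,\qquad \zeta_t=H_t\zeta .$$
By (6), $\hat H_tQ(f)\le1-\hat H_t(\zeta^2)\le1-c\zeta_t^2$. Combine this with (7), the inequality $\sqrt a\le(1+a)/2$, and the continuity of $\partial_tF_t$ and $\zeta_t$. At every point, the $d_w$-slope satisfies
$$\mathrm{lip}_wF_t\le1+Ct-ct(\partial_tF_t)^2-c\zeta_t^2 .$$

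Fix $x\in O$, let $r=\rho(x)$, and let $t\le r^2$. Let $\sigma:[0,r]\to X$ be a unit-speed $d_w$-geodesic from $o$ to $x$, and set $\tau(s)=t\min(1,4s^2/r^2)$. For almost every $s$, Young's inequality gives
$$\frac d{ds}F_{\tau(s)}(\sigma_s)\le1+Ct+\frac{\tau'(s)^2}{4c\,\tau(s)}-c\,\zeta_{\tau(s)}(\sigma_s)^2 .$$
Here $\tau'^2/\tau\le16t/r^2$.

By (8), $\zeta_t$ is $C_0t^{-1/2}$-Lipschitz for some $C_0\ge1$. So $\zeta_t(\sigma_s)\ge\zeta_t(x)/2$ on a final interval of length $\sqrt t\,\zeta_t(x)/(2C_0)\le r/2$. Since $f(x)=f(o)+r$, integration yields
$$H_tf(x)-f(x)\le\frac{Ct}{\rho(x)}-c\sqrt t\,\zeta_t(x)^3 .$$
Integrate against $t^{-1}\phi\,dm_1$ and let $t\to0$. The left side tends to the finite number $-\mathcal E(\rho,\phi)$. This forces $\int\zeta^3\phi\,dm_1=0$, and it also gives the asserted inequality. ∎

Now take $\phi=\rho^{1-N}\chi(\rho)$ with $0\le\chi\in C_c^\infty(0,1)$. Since $\Gamma(\rho)m=\hat m$ on $O$, the measure $s^{1-N}\rho_\#\hat m$ has nonpositive distributional derivative on $(0,1)$. Hence $r^{-N}\hat m(B_w(o,r))$ is nonincreasing there. This proves doubling for $(X,d,m)$ at radii $r\le c$.

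### The Poincaré inequality

We use the classical route through a near-diagonal heat kernel lower bound, due to Kusuoka–Stroock and Saloff-Coste.

By (8), if $g_j\downarrow0$ in $L^2\cap L^\infty$ almost everywhere, then $H_tg_j\to0$ at every point. So $H_t$ has a kernel $\pi_t$ with respect to $m_1$, and
$$\|\pi_t(x,\cdot)-\pi_t(y,\cdot)\|_1\le Cd(x,y)/\sqrt t .$$

Let $B=B(o,r)$, $t=A^2r^2$, $R=A^2r$ and $\Omega=B(o,3R)$, where $A$ is large and $r$ is small. Let $0\le\chi\le1$ be $R^{-1}$-Lipschitz, equal to $1$ on $B(o,R)$ and to $0$ outside $B(o,2R)$. With $\epsilon=1/20$, we can choose $A=A(n,\delta)$ so that
$$\|H_s\chi-\chi\|_\infty\le\epsilon\quad(s\le t),\qquad\|\pi_t(x,\cdot)-\pi_t(y,\cdot)\|_1\le\epsilon\quad(x,y\in B).$$

Let $H^\Omega_t$ be the semigroup killed outside $\Omega$, with kernel $\pi_t^\Omega\le\pi_t$. The strong Markov property gives $H_t^\Omega\chi\ge H_t\chi-\epsilon\ge1-2\epsilon$ on $B$. Thus $\|\pi_t(x,\cdot)-\pi_t^\Omega(x,\cdot)\|_1\le2\epsilon$ for almost every $x\in B$. For almost every $x,y\in B$ it follows that
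$$\int_\Omega\min\{\pi^\Omega_t(x,\cdot),\pi^\Omega_t(y,\cdot)\}\,dm_1\ge\tfrac12 .$$
By Cauchy–Schwarz, $\pi^\Omega_{2t}(x,y)\ge1/(4m_1(\Omega))$.

For $a>0$, the form $\mathcal E^a(f)=\int(1_\Omega+a1_{\Omega^c})\Gamma(f)\,dm$ on $L^2(m_1)$ has the same part on $\Omega$ as $\mathcal E$. Its semigroup therefore dominates $H^\Omega$, and the spectral theorem gives
$$\frac12\iint\pi_{2t}^\Omega(x,y)(f(x)-f(y))^2dm_1dm_1\le2t\,\mathcal E^a(f).$$
Let $a\to0$ and use doubling. We obtain $\int_B|f-f_B|^2dm\le Cr^2\int_\Omega\Gamma(f)\,dm$ for $r\le c$.

In a geodesic space, the standard covering and chaining arguments [HK, St2] replace $\Omega$ by $B$ and extend both inequalities to $r\le1$.

### The heat kernel

Call a strongly local regular Dirichlet space a *PI space* if its intrinsic distance $d$ is proper and induces the topology, and if doubling and the Poincaré inequality hold for $r\le1$. On a PI space, $V(x,jr)\le e^{Cj}V(x,r)$ for $r\le1\le j$. By [St2], there is a continuous heat kernel such that, for $t\le1$, $j\ge0$ and $\varepsilon>0$,
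$$p_t(x,x)\ge\frac c{V(x,\sqrt t)},\qquad t^j|\partial_t^jp_t(x,y)|\le\frac{C_{j,\varepsilon}}{V(x,\sqrt t)}\,e^{-\frac{d(x,y)^2}{(4+\varepsilon)t}}.\tag{9}$$
Also $P_t1=1$. Consequently $\|\Delta P_tg\|_\infty\le Ct^{-1}\|g\|_\infty$ and $\|P_tg-g\|_\infty\le C\sqrt t\,\mathrm{Lip}(g)$.

In our space, apply (8) to $f=H_tf-\int_0^tH_sLf\,ds$. This gives
$$\mathrm{Lip}(f)\le C\big(t^{-1/2}\|f\|_\infty+t^{1/2}\|\Delta f\|_\infty\big).$$
Taking $f=P_tg$ proves the last estimate of Theorem B, first for $g\in L^2\cap L^\infty$ and then for bounded $g$ by approximation. ∎

## 5. A heat kernel criterion for rectifiability and constant dimension

In this section $X$ is any PI space with more than one point, and constants may depend on $X$. Such a space has a carré du champ, and
$$|\nabla u|\le\mathrm{lip}\,u\le C|\nabla u|\quad\text{a.e.}\tag{10}$$
for Lipschitz $u$ [KZ]. If $\mathcal E$ is the Cheeger energy, then $C=1$ [Ch].

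Let $\mathcal R$ be the span of the functions $P_sg$ with $0<s\le1$ and $g\in C_c(X)$. Let $\mathcal C$ consist of the functions $F(u_1,\dots,u_l)$, with $u_i\in\mathcal R$ and $F$ smooth and zero near $0$. Both spaces are dense in $\mathcal F$, and elements of $\mathcal C$ have compact support.

On any given ball, each $u\in\mathcal R$ agrees with an element of $\mathcal C$, namely $u\,\eta(P_s\chi)$. Here $\chi$ is a Lipschitz cutoff, $s$ is small, and $\eta$ is smooth, zero near $0$ and one near $1$.

**Theorem 5.** Assume the following.

(a) $\mathrm{Lip}(P_tg)\le Ct^{-1/2}\|g\|_\infty$ for $t\le1$.

(b) For each $\phi\in\mathcal C$ there is $h\in L^2$ such that, for all $u,v\in\mathcal R$,
$$\Big|\int\big(\Gamma(\phi,u)\Delta v+\Gamma(\phi,v)\Delta u\big)dm\Big|\le\int h|\nabla u||\nabla v|\,dm .$$

(c) Gram matrices of elements of $\mathcal R$ have rank at most $n$ almost everywhere.

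Then there is an integer $1\le\ell\le n$ such that $m\ll\mathcal H^\ell$ and almost all of $X$ is covered by countably many bi-Lipschitz images of subsets of $\mathbb R^\ell$. If $\mathcal E$ is the Cheeger energy, all conclusions of Theorem A hold.

The use of commutators and maximal functions below is inspired by Ambrosio–Trevisan [AT] and Brué–Semola [BS].

### Step 1. Kernel and commutator bounds

Put
$$h^*(x)=\sup_{r>0}\Big(\frac1{V(x,r)}\int_{B(x,r)}h^2dm\Big)^{1/2}.$$
For $h\in L^2$, the maximal theorem shows that $h^*$ is locally in weak $L^2$. In particular $h^*\in L^1_{loc}$.

For $t\le1$ and $u=p_t(x,\cdot)$, write $[u]=u+\sqrt t|\nabla u|+t|\Delta u|$. Then
$$[u]\le\frac C{V(x,\sqrt t)},\qquad\int h\,[u]\,dm\le Ch^*(x)\quad(h\ge0).\tag{11}$$
The first bound follows from (9) and (a). For the second, (9) and Caccioppoli's inequality bound the integral of $[u]^2$ over $\{j\sqrt t\le d(x,\cdot)<(j+1)\sqrt t\}$ by $Ce^{-cj^2}/V(x,\sqrt t)$. Apply Cauchy–Schwarz and sum over $j$.

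Fix $\phi\in\mathcal C$ and write $Zu=\Gamma(\phi,u)$. Both $|\nabla\phi|$ and $\Delta\phi$ are bounded. Enlarge $h$ so that $h\ge|\Delta\phi|$. By (a) and approximation, (b) extends to $u,v\in\bigcup_{s>0}P_s(L^2\cap L^\infty)$.

Let $u_s,v_s$ be curves in this class with $\partial_su=\Delta u$ and $\partial_sv=-\Delta v$. Integration by parts gives
$$\frac d{ds}\int vZu\,dm=-\int(Zu\,\Delta v+Zv\,\Delta u+v\,\Delta u\,\Delta\phi)\,dm .$$
Hence
$$\Big|\frac d{ds}\int vZu\,dm\Big|\le\int h\big(|\nabla u||\nabla v|+|v||\Delta u|\big)dm.\tag{12}$$

### Step 2. An approximate Galilean identity

We claim that $u_t=p_t(y,\cdot)$ satisfies
$$\big\|2t\,Zu_t+(\phi-\phi(y))u_t\big\|_1\le Ct\,h^*(y).\tag{13}$$
In Euclidean space, the left side vanishes for linear $\phi$.

Let $g\in L^2$ with $|g|\le1$, and put $v_s=P_{t-s}g$. Define
$$J(s)=\int v_s\big[2sZu_s+(\phi-\phi(y))u_s\big]dm .$$
The integral $\int u_sv_s\,dm$ is constant, and
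$$\frac d{ds}\int\phi uv\,dm=-2\int vZu\,dm-\int uv\Delta\phi\,dm .$$
Therefore $J'=2s\frac d{ds}\int vZu\,dm-\int uv\Delta\phi\,dm$. By (a), (11) and (12),
$$|J'(s)|\le Ch^*(y)\Big(1+\sqrt{\tfrac s{t-s}}\Big).$$
Also $|J(s)|\le C_\phi\sqrt s$, by (9) and by (11) with $h=1$. Integrating over $(0,t)$ proves (13).

### Step 3. Charts

Choose a countable subset of $\mathcal C$ that is dense in $\mathcal F$. Let $\ell(x)\le n$ be the rank of its Gram matrix at $x$.

Up to a null set, $X$ is a countable union of Borel sets $E$ of the following kind. On $E$ the function $\ell$ is constant, and a fixed tuple $\Phi=(\phi_1,\dots,\phi_\ell)$ from $\mathcal C$ has invertible Gram matrix $G$. By density, every $u\in\mathcal F_{loc}$ has $\nabla u\in\mathrm{span}(\nabla\phi_i)$ almost everywhere on $E$.

Let $y\in E$ be a density point of $E$ and a Lebesgue point of $G$, at which the functions $h^*$ belonging to the $\phi_i$ are finite. Almost every $y\in E$ qualifies. Put $\Psi=G(y)^{-1/2}(\Phi-\Phi(y))$. We show that
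$$\liminf_{x\to y}\frac{|\Psi(x)|}{d(x,y)}\ge1.\tag{14}$$

Fix $A\ge1$. With $u_t=p_t(y,\cdot)$, set
$$B_t=B(y,2A\sqrt t),\qquad W_t=V(y,\sqrt t)\,u_t\,e^{|\Psi|^2/4t}.$$
By (11), $W_t+\sqrt t\,\mathrm{Lip}(W_t)$ is bounded on $B_t$, uniformly in $t$. The chain rule gives
$$\Gamma(\Psi_i,W_t)=\frac{V(y,\sqrt t)e^{|\Psi|^2/4t}}{2t}\Big[2t\,\Gamma(\Psi_i,u_t)+\Psi_iu_t+u_t\sum_j\Psi_j\big(\Gamma(\Psi_i,\Psi_j)-\delta_{ij}\big)\Big].$$
By (13) and the Lebesgue point property, the average of $\sqrt t\,|\Gamma(\Psi_i,W_t)|$ over $B_t$ tends to $0$ as $t\to0$.

The subset of $E$ where $(\Gamma(\Psi_i,\Psi_j))\ge\frac12I$ has density one at $y$. On it, $|\nabla W_t|^2\le2\sum_i\Gamma(\Psi_i,W_t)^2$. Using the uniform Lipschitz bound, we conclude that the average of $t|\nabla W_t|^2$ over $B_t$ tends to $0$.

By the Poincaré inequality, the mean oscillation of $W_t$ on $B_t$ tends to $0$. By doubling and the Lipschitz bound, so does its oscillation on $\overline B(y,A\sqrt t)$.

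Now $W_t(y)\ge c$ by (9). So, for $d(x,y)=A\sqrt t$ and $t$ small,
$$\frac c2\le W_t(x)\le C_\varepsilon\exp\Big(A^2\Big[\frac{|\Psi(x)|^2}{4\,d(x,y)^2}-\frac1{4+\varepsilon}\Big]\Big).$$
The constants $c$ and $C_\varepsilon$ do not depend on $A$. Letting $x\to y$, then $A\to\infty$, then $\varepsilon\to0$ proves (14). In particular $\ell\ge1$, because $X$ has no isolated points.

By the theorems of Lusin and Egorov, almost all of $E$ is covered by countably many compact sets $E'$ on which $G$ is continuous and (14) holds uniformly. After cutting these into small pieces, $\Phi$ is bi-Lipschitz on each.

For Lipschitz $u$, apply (10) to $u-a\cdot\Phi$, first for rational $a$ and then for all $a$ by continuity. At almost every $y\in E$, exactly one $a$ satisfies $\mathrm{lip}(u-a\cdot\Phi)(y)=0$. Thus the pairs $(E,\Phi)$ form a differentiable structure in Cheeger's sense. For every chart of such a structure, $\Phi_\#(m|_E)\ll\mathcal L^\ell$, by De Philippis–Marchese–Rindler [DMR]. It follows that $m|_E\ll\mathcal H^\ell$. Lebesgue differentiation then gives, for almost every $x$,
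$$V(x,r)\asymp r^{\ell(x)}\qquad(r\to0).\tag{15}$$

Suppose that $\mathcal E$ is the Cheeger energy. Then (10), with $C=1$, gives $\limsup_{x\to y}|\Psi(x)|/d(x,y)\le1$ for almost every $y\in E$. We may take this to be uniform on $E'$ as well. For $y\in E'$ we obtain
$$\frac{|\Psi(x)-\Psi(x')|}{d(x,x')}\longrightarrow1\qquad\text{as }x,x'\to y\text{ in }E'.$$
This gives the $(1+\varepsilon)$-bi-Lipschitz pieces.

Almost every $y\in E'$ is a density point of $E'$ at which $\Phi(y)$ is a Lebesgue point, with positive value, of the density of $\Phi_\#(m|_{E'})$. At such a point, $E'$ is $o(r)$-dense in $B(y,r)$, and $\Psi(E')$ is $o(r)$-dense in $B(0,r)$. The maps $\Psi/r$ therefore realize measured convergence of the normalized blow-ups to $\mathbb R^\ell$.

### Step 4. The dimension is constant

Let $q_t(x)=p_t(x,x)$. The key estimate is uniform in $t\le1$: for $\phi\in\mathcal C$,
$$|Z\log q_t|\le Ch^*+\|\Delta\phi\|_\infty\quad\text{a.e.}\tag{16}$$

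Put $t=2\tau$. Apply (12) to $u_s=p_{\tau+s}(y,\cdot)$ and $v_s=p_{\tau-s}(x,\cdot)$ for $0\le s<\tau$. Use the first bound of (11) for $u$ and the second for $v$. This gives
$$\Big|\frac d{ds}P_{\tau-s}(Zu_s)(x)\Big|\le Cq_t(y)h^*(x)\Big(\frac1{\sqrt{\tau(\tau-s)}}+\frac1\tau\Big).$$
As $s\to\tau$, $P_{\tau-s}Zu_s\to Zp_t(y,\cdot)$ in $L^2$. Hence, for almost every $x$ and all $y$ in a fixed countable dense set,
$$\Big|Zp_t(y,\cdot)(x)-\int p_\tau(x,\cdot)\,Zp_\tau(y,\cdot)\,dm\Big|\le Cq_t(y)h^*(x).\tag{17}$$

We let $y\to x$. Put $D_{x,y}=p_\tau(x,\cdot)-p_\tau(y,\cdot)$. By continuity and (9), $\|D_{x,y}\|_\infty\to0$. So the integral in (17) differs by $o(1)$ from
$$\int p_\tau(y,\cdot)Zp_\tau(y,\cdot)\,dm=-\tfrac12\int p_\tau(y,\cdot)^2\Delta\phi\,dm,$$
whose absolute value is at most $\frac12\|\Delta\phi\|_\infty q_t(y)$.

Next, $q_t(x)-2p_t(y,x)+q_t(y)=\|D_{x,y}\|_2^2$. By (a), $\|D_{x,x'}\|_1\le C\tau^{-1/2}d(x,x')$. Therefore
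$$\big|\|D_{x,y}\|_2^2-\|D_{x',y}\|_2^2\big|\le C\tau^{-1/2}d(x,x')\big(\|D_{x,y}\|_\infty+\|D_{x',y}\|_\infty\big).$$
Thus $q_t$ is locally Lipschitz, and $2Zp_t(y,\cdot)(x)\to Zq_t(x)$ for almost every $x$. This proves (16).

Now define
$$\ell_t=\frac{2\log q_t}{|\log t|},\qquad t\le\tfrac12 .$$
By (9) and doubling, these functions are locally uniformly bounded. By (15), $\ell_t\to\ell$ almost everywhere. By (16), $Z\ell_t\to0$ in $L^1_{loc}$. So for $\psi\in\mathrm{Lip}_c(X)$,
$$\int\ell\,\big(\psi\Delta\phi+\Gamma(\psi,\phi)\big)dm=-\lim_{t\to0}\int\psi\,Z\ell_t\,dm=0 .$$
By locality, this identity also holds for $\phi=P_sg\in\mathcal R$. For such $\phi$, both $|\nabla\phi|$ and $\Delta\phi$ are integrable by (11). Letting $\psi\uparrow1$ gives $\int\ell\,\partial_sP_sg\,dm=0$.

Hence $P_s\ell=\ell$ almost everywhere. The function $P_s\ell$ is then continuous and integer-valued on the connected space $X$, so it is constant. This completes the proof of Theorem 5. ∎

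## 6. Proofs of Theorems A and C

**Proof of Theorem A.** By Theorem B, $X$ is a PI space satisfying (a). We have $\mathcal R\subset\mathcal T$ by (9), and $\mathcal C\subset\mathcal T$ by the chain rule. Lemma 1(ii) gives (c). Integrating the definition of the Hessian gives
$$\int\big(\Gamma(\phi,u)\Delta v+\Gamma(\phi,v)\Delta u\big)dm=\int\big(\Delta\phi\,\Gamma(u,v)-2\,\mathrm{Hess}\,\phi(u,v)\big)dm .$$
So Lemma 1(i) gives (b), with $h=2\gamma(\phi)^{1/2}+|\Delta\phi|$. This function vanishes outside the support of $\phi$. It lies in $L^2$ because
$$\int\gamma(\phi)\,dm\le\mu_\phi(X)=\int(\Delta\phi)^2dm+\int\Gamma(\phi)\,d\kappa.\tag{18}$$
Theorem 5 now applies. ∎

**Proof of Theorem C.** Precompactness follows from Theorem B and Gromov's theorem. Let $X_i\to X$, with all spaces embedded in one proper space $Y$.

We use the compactness theorem for uniformly PI spaces, due to Kasue and Carron–Mondello–Tewodrose [CMT1, Theorem 1.17]. After passing to a subsequence, $X$ carries a Dirichlet form that makes it a PI space, with intrinsic distance bi-Lipschitz to $d$, and the heat kernels converge locally uniformly. We verify (a)–(c) for this form.

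For $g\in C_c(Y)$, let $u_i=P^i_sg$ and $u=P_sg$. By (9), $u_i\to u$ and $\Delta u_i\to\Delta u$ locally uniformly, with uniform Gaussian tails. Thus (a) passes to the limit. Extend these approximations to $\mathcal R$ by linear combination and to $\mathcal C$ by composition.

For $\phi\in\mathcal C$, the approximations $\phi_i$ have uniformly bounded supports, gradients and Laplacians. By (1) and (18), the functions $h_i$ are bounded in $L^2$. By Lemma 1(iii), the functions $\Gamma(\phi_i)$ have bounded energy. Hence, for $u\in\mathcal R$, the functions $\Gamma(u_i)$ are uniformly bounded and have locally bounded energy.

For $u,v\in\mathcal R$, we can pass to the limit in
$$\int v_i\Gamma(u_i)\,dm_i=\int\big(\tfrac12u_i^2\Delta v_i-v_iu_i\Delta u_i\big)dm_i .$$
Since $\|P_s^ig-g\|_\infty\le C\sqrt s\,\mathrm{Lip}(g)$, this shows that $\Gamma(u_i)m_i\rightharpoonup\Gamma(u)m$.

Uniform doubling and Poincaré inequalities bound the local $L^2$-distance from $\Gamma(u_i)$ to its averages on $r$-balls by a constant times $r$. So $\Gamma(u_i)\to\Gamma(u)$ strongly in $L^2_{loc}$. By polarization, all Gram matrices converge strongly and boundedly. This gives (c). It also gives (b), with $h$ a weak $L^2$ limit of the $h_i$. Apply Theorem 5. ∎

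## 7. Proof of Theorem D

The constant $\delta_n$ is known to be critical for certain spectral Ricci bounds [BC, AX]. We use a warped-product identity from those papers.

Let $f$ be smooth and convex, with $f=1$ for $s\le-\epsilon$ and $f=1+s$ for $s\ge\epsilon$. The manifold
$$M_\epsilon=\big(\mathbb R\times S^{n-1},\ ds^2+f(s)^2g_{S^{n-1}}\big)$$
is a half-cylinder attached to the exterior of a Euclidean ball. Its Ricci eigenvalues are $-(n-1)f''/f$ and $-f''/f+(n-2)(1-f'^2)/f^2$. Hence $\mathrm{Ric}_-=(n-1)f''/f$.

Since $-\Delta f^{2-n}=(n-2)f^{1-n}f''$, the function $\psi=\delta_n(1+\epsilon)^{n-2}f^{2-n}$ satisfies
$$-\Delta\psi\ge\mathrm{Ric}_-,\qquad 0<\psi\le\delta_n(1+\epsilon)^{n-2}.$$
Consequently $\int_0^TP_t\mathrm{Ric}_-\,dt\le\psi-P_T\psi$.

**Failure of doubling at $\delta_n$.** The $s$-coordinate of Brownian motion has drift $(n-1)f'/f\le n-1$. With probability at least $\frac12$, its increment at time $T$ is therefore at most $nT$. It follows that $P_T\psi\ge\frac12(1+nT)^{2-n}\psi$.

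So for every $T$ we can choose $\epsilon$ with $\mathsf k_T(\mathrm{Ric}_-)\le\delta_n$. Let $r=\sqrt T/2$ be large, and let $x$ lie at $s=-r$. Then $V(x,r)\le Cr$, whereas $V(x,2r)\ge cr^n$. Rescale to $T=1$. The doubling constants are unbounded.

**Failure of precompactness above $\delta_n$.** Fix $\epsilon$ with $\sup\psi<\delta$. Attach such a half-cylinder to $\mathbb R^n$ at every point of $4D\mathbb Z^n$, where $D$ is large. Cut off each copy of $\psi$ between the radii $D$ and $2D$, and call their sum $\tilde\psi$. Then
$$0\le\tilde\psi\le\sup\psi,\qquad -\Delta\tilde\psi\ge\mathrm{Ric}_--CD^{-n}.$$
Hence $\mathsf k_T(\mathrm{Ric}_-)\le\sup\psi+CTD^{-n}$. For $T=D^{5/2}$, this is less than $\delta$ when $D$ is large.

Points at depth $\sqrt T$ in distinct cylinders are $\sqrt T$-separated. A ball of radius $3\sqrt T$ centered in the Euclidean part contains at least $c(\sqrt T/D)^n$ of them, and this number tends to infinity with $D$. After rescaling to $T=1$, no subsequence converges. ∎
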